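\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ls}{\lesssim}
\newcommand{\TV}{\operatorname{TV}}

\title{Geometric blowup and generic cusps for 1D quasilinear\\ strictly hyperbolic systems with general large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the $n\times n$ strictly hyperbolic system $\p_tu+A(u)\p_xu=0$, Li, Xu and Yin found a class of data, with small amplitude and large gradient, whose first singularity is a single $C^{1/3}$ cusp. We treat data of any size and shape. Suppose that, up to the blowup time $T$, the solution stays in a compact set of states and its total variation does not tend to infinity. We prove that the total interaction of waves is then finite and that the blowup is geometric. If every field is genuinely nonlinear or linearly degenerate, the gradient grows exactly like $(T-t)^{-1}$. For such systems we also prove that a generic $C^4$ datum has one of three behaviours: the solution is global, its amplitude or total variation blows up, or its first singularity is a single nondegenerate $C^{1/3}$ cusp.
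\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the first singularity of classical solutions to
\begin{equation}\label{eq}
\p_tu+A(u)\p_xu=0,\qquad u(0,x)=u_0(x),\qquad x\in\R .
\end{equation}
Here $u$ takes values in an open set $\Omega\subset\R^n$, and the smooth matrix $A$ has real eigenvalues $\la_1<\dots<\la_n$, with smooth right and left eigenvectors $r_i,\ell_i$ satisfying $\ell_ir_j=\delta_{ij}$. We assume no conservative form, entropy or Riemann coordinates. Put $g_i=\nabla\la_i\cdot r_i$. The $i$th field is genuinely nonlinear if $g_i$ never vanishes, in which case we normalize $g_i\equiv1$. It is linearly degenerate if $g_i\equiv0$. Some of our results use the standard hypothesis
\begin{equation}\tag{L}\label{L}
\text{every field is genuinely nonlinear or linearly degenerate.}
\end{equation}

\subsection{Earlier results and problems}

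For scalar equations and $2\times2$ systems, gradient blowup is understood through Riemann invariants \cite{Lax,Kong}. It is caused by the focusing of characteristics, which Alinhac \cite{Al} calls geometric blowup. For $n\ge3$ and small data, blowup and its mechanism are treated in \cite{John,Liu,Ho,Al,Dai}. Ding and Yin \cite{DY} describe the resulting cusp under a nondegeneracy condition.

Li, Xu and Yin \cite{LXY} asked whether geometric blowup also occurs for large data when $n\ge3$. They took data of small amplitude, with one component close to a rescaled self-similar Burgers profile and the others much less steep. They proved that the first component forms a $C^{1/3}$ cusp at the rate $(T-t)^{-1}$, while the others remain $C^1$. The strongest general result known to us is due to Anderson, Chaturvedi and Graham \cite{ACG}. They prove that shock formation is stable near simple waves of large amplitude, under an additional condition for intermediate families, and they expand the nondegenerate cusp to all orders. For the Euler equations, Neal, Shkoller and Vicol \cite{NSV} construct cusps of every odd order.

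These results for $n\ge3$ are perturbative. General solutions can behave differently: Jenssen and Young \cite{JY} give examples in which the amplitude blows up at the first singular time. This leaves two problems.

\smallskip
{\bf Q1.} Which of the blowups arising from arbitrary data are geometric?

{\bf Q2.} Is the single cusp of \cite{LXY} the typical one?
\smallskip

The second problem is raised and left open in \cite[Section 1.3]{ACG}. Genericity results are known for scalar laws \cite{Sch} and for systems of two equations \cite{Ra,Sh}.

\subsection{Statement of main results}

Let $\mathcal X$ be the Banach space of maps $u_0\in C^4(\R;\R^n)$ such that $u_0'\in L^1$ and the derivatives of orders $1$ to $4$ vanish at infinity. Its norm is $\|u_0\|_{C^4}+\|u_0'\|_{L^1}$. Let $\mathcal D\subset\mathcal X$ be the open set of maps whose range is relatively compact in $\Omega$. For $u_0\in\mathcal D$, let $T$ be the lifespan of the classical solution, and define
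\[
w_i=\ell_i(u)\p_xu,\qquad \p_tX_i=\la_i(u(t,X_i)),\quad X_i(0,\al)=\al,\qquad \rho_i=\p_\al X_i>0 .
\]
We call $\al$ the label of the characteristic $X_i(\cdot,\al)$. This characteristic is \emph{focusing} if $\rho_i(t,\al)\to0$ as $t\to T$. We call $u_0$ \emph{tame} if $T<\infty$, the solution stays in a compact subset of $\Omega$, and
\[
\liminf_{t\to T}\TV(u(t,\cdot))<\infty .
\]
No smallness is involved in this definition. The first two theorems answer Q1.

\begin{thm}\label{T1}
For every strictly hyperbolic system and every tame datum,
\begin{equation}\label{Qfin}
\int_0^T\!\!\int_\R\sum_{j<k}|w_jw_k|\,dx\,dt<\infty,\qquad \sup_{t<T}\TV(u(t,\cdot))<\infty .
\end{equation}
Moreover, the characteristics of some family $i$ are infinitely compressed:
\[
\inf\{\rho_i(t,\al)/\rho_i(t',\al):\ \al\in\R,\ 0\le t'\le t<T\}=0 .
\]
\end{thm}

\begin{thm}\label{T2}
Assume \eqref{L}, and let $u_0$ be tame.
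\begin{enumerate}[$(1)$]
\item There is $C$ such that $C^{-1}\le(T-t)\|\p_xu(t,\cdot)\|_{L^\infty}\le C$ for $0\le t<T$.
\item Every $\rho_i(t,\al)$ has a finite limit $\rho_i(T,\al)$. A focusing characteristic belongs to a genuinely nonlinear family. Along it, $(T-t)w_i\to-1$ and $\rho_i/(T-t)$ has a finite positive limit.
\item $\p_xu$ is unbounded near $(T,x_0)$ if and only if a focusing characteristic ends at $(T,x_0)$.
\end{enumerate}
\end{thm}

Let $\mathcal C$ be the set of tame data with exactly one focusing characteristic $X_i(\cdot,\al_*)$ among all families, and with $\rho_i(T,\al)\ge c(\al-\al_*)^2$ near $\al_*$ for some $c>0$. Our main theorem answers Q2 for tame data.

\begin{thm}\label{T3}
Assume \eqref{L}.
\begin{enumerate}[$(1)$]
\item $\mathcal C$ is open in $\mathcal D$, and the tame data outside $\mathcal C$ form a meager set. Thus, for every $u_0$ in a dense $G_\delta$ subset of $\mathcal D$, exactly one of the following holds:
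\begin{enumerate}[$(a)$]
\item $T=\infty$;
\item $T<\infty$, and $u$ leaves every compact subset of $\Omega$ or $\TV(u(t,\cdot))\to\infty$;
\item $u_0\in\mathcal C$.
\end{enumerate}
\item If $u_0$ is tame and $u$ extends continuously to $t=T$, then $u_0$ has a neighbourhood that consists of tame data and in which $\mathcal C$ is dense.
\item For $u_0\in\mathcal C$, the only singular point at time $T$ is $x_*=X_i(T,\al_*)$. The functions $u$ and $w_j$, $j\ne i$, are continuous up to $t=T$ and bounded in $C^{1/3}(\R)$. With $u_*=u(T,x_*)$ and some $a>0$,
\[
u(T,x)=u_*-a(x-x_*)^{1/3}r_i(u_*)+O(|x-x_*|^{2/3}).
\]
If $\varphi$ is smooth and $\nabla\varphi\cdot r_i=0$, then $\varphi(u)$ is bounded in $C^{1,1/3}(\R)$.
\end{enumerate}
\end{thm}

For data of small variation and arbitrarily large gradient, alternative $(b)$ does not occur.

\begin{cor}\label{C4}
For each compact $K\subset\Omega$ there is $\ve_*>0$ with the following properties. Let $\mathcal S$ be the open set of data whose range is relatively compact in the interior of $K$ and whose total variation is less than $\ve_*$.
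\begin{enumerate}[$(1)$]
\item Under \eqref{L}, the data in $\mathcal S$ with $T<\infty$ are tame. They form an open set in which $\mathcal C$ is open and dense.
\item Assume only that the $i$th field is genuinely nonlinear. Then all data in $\mathcal S$ with
\[
\|w_j(0,\cdot)\|_{L^\infty}<\ve_*\sup_x\,(-w_i(0,x))\qquad(j\ne i)
\]
are tame, $\mathcal C$ is open and dense among them, and Theorem \ref{T3}$(3)$ holds.
\end{enumerate}
\end{cor}

\begin{rem}
The data of \cite{LXY}, once made constant far from the singularity, lie in the set of Corollary \ref{C4}(2). Theorems \ref{T1}--\ref{T3} need no small amplitude, prescribed profile, dominant family or nearby simple wave. The shape of the cusp in Theorem \ref{T3}(3) agrees with the one found in \cite{LXY,DY,ACG,NSV}. What is new is its genericity.
\end{rem}

\begin{rem}
We do not prove genericity in $C^k$ for $k\ge5$. The number of derivatives matters in Proposition \ref{sep}, where families that focus simultaneously are separated. We say nothing about the structure of the singularities in alternative $(b)$. Our results concern only the first singular time; for later times, generic piecewise smoothness fails for systems \cite{CS}.
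\end{rem}

\subsection{Comments on the proofs}

We use John's wave decomposition \cite{John}, Glimm's interaction estimate \cite{Gl} in the continuous form of \cite{Sc,Br}, and Bressan's $L^1$ estimate for first variations \cite{Br}. Regularity in characteristic coordinates, when only one family focuses, is an idea from \cite{Al,DY,ACG,NSV}. We prove the versions that we need. Three further difficulties arise.

$\bullet$ Glimm's estimate fails where a large amount of variation concentrates. We cross the backward cone of such a point from left to right, one family at a time, and use the characteristics of that family in place of time slices.

$\bullet$ Several families may focus at the same point, so that no single characteristic coordinate makes the solution smooth. A favourable sign in the equation for $\p_x^3u$ still gives $|\p_x^2u|\ls(T-t)^{-21/8}$. This bound lets us show that a $C^4$-small perturbation makes one family focus before the others.

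$\bullet$ A whole interval of characteristics may collapse to a point, and such a wave can amplify perturbations. We show that, up to a small power of $T-t$, the amplification is controlled by finitely many averages at each scale. This is in the spirit of the determining volume elements of \cite{JT}. A counting argument then shows that collapse is not generic.

Section \ref{S2} contains the equations and the basic estimates. Section \ref{S3} bounds the total interaction, and Section \ref{S4} determines the blowup rate. Sections \ref{S5} and \ref{S6} treat solutions with small local variation, and Section \ref{S7} treats collapse. The main theorems are proved in Section \ref{S8}. The Appendix records three interpolation inequalities.

\section{Reduction to transport equations}\label{S2}

\subsection{Notation and equations}

We use the following classical facts; see \cite[Chapter 4]{Ho} and \cite[Chapter 2]{Ma}. Each $u_0\in\mathcal D$ has a unique maximal $C^4$ solution. If $T<\infty$ and $u$ stays in a compact subset of $\Omega$, then $\p_xu$ is unbounded. If data converge to $u_0$ in $C^1$ and $t_0<T$, then their solutions eventually exist on $[0,t_0]$, converge there in $C^1$, and are bounded there in $C^4$ if the data are. By finite speed of propagation, $\p_xu\to0$ as $|x|\to\infty$, uniformly on bounded subsets of $[0,T)$. We call a datum \emph{smooth} if $u_0'\in C_c^\infty$. Smooth data are dense, and their solutions are smooth, also with respect to parameters.

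Given a compact set $K$ of states, put $\Lambda=1+\max_{i,K}|\la_i|$, and let $d\in(0,1]$ be a lower bound for the gaps $\la_{i+1}-\la_i$ on $K$. We write $f\ls g$ for $f\le Cg$, and $f\approx g$ for $f\ls g\ls f$. In Sections \ref{S2} and \ref{S3} these constants depend only on $K$. Set
\[
\tau=T-t,\qquad D_i=\p_t+\la_i\p_x,\qquad |w|=\sum_j|w_j|,\qquad \hat w_i=\sum_{j\ne i}|w_j|,\qquad Q(G)=\iint_G\sum_{j<k}|w_jw_k| .
\]
An integral $\int\hat w_i\,dt$ is always taken along an $i$-characteristic.

Since $\p_xu=\sum w_jr_j$ and $\p_tu=-\sum\la_jw_jr_j$, we have
\begin{equation}\label{Du}
D_iu=\sum_{j\ne i}(\la_i-\la_j)w_jr_j .
\end{equation}
Equality of the mixed derivatives of $u$ gives $\sum_j(\p_tw_j+\p_x(\la_jw_j))r_j=-\sum_jw_jD_jr_j$. Hence, with coefficients that are smooth functions of $u$,
\begin{align}
\p_tw_i+\p_x(\la_iw_i)&=\sum_{j\ne k}\Gamma_{ijk}w_jw_k,\label{cons}\\
D_iw_i&=-g_iw_i^2+\sum_{j\ne k}\Gamma'_{ijk}w_jw_k.\label{ric}
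\end{align}
Along an $i$-characteristic, $\rho_i$ and $m_i=\rho_iw_i$ satisfy
\begin{equation}\label{lag}
\p_t\rho_i=g_im_i+\rho_i\sum_{j\ne i}(\nabla\la_i\cdot r_j)w_j,\qquad \p_tm_i=\rho_i\sum_{j\ne k}\Gamma_{ijk}w_jw_k .
\end{equation}
A first variation $v=\sum v_jr_j$ of $u$ solves $\p_tv+\p_x(Av)=(\nabla A\cdot\p_xu)v-(\nabla A\cdot v)\p_xu$. The right side is antisymmetric in $v$ and $\p_xu$. Together with \eqref{Du}, this gives
\begin{equation}\label{lin}
\p_tv_i+\p_x(\la_iv_i)=\sum_{j\ne k}\tilde\Gamma_{ijk}v_jw_k .
\end{equation}

\subsection{Interaction estimates}

Let $G=\{t_0\le t\le t_1,\ a(t)\le x\le b(t)\}$, where $a\le b$ are Lipschitz, and let $u:G\to K$ be any $C^1$ map. For $f\in C^1(G)$, let $\mathrm{In}$ and $\mathrm{Out}$ be the total fluxes of the vector field $|f|(1,\la_j)$ into and out of $G$, including those through the bottom and the top. Put
\[
N_j(f)=\min(\mathrm{In},\mathrm{Out})+\iint_G|\p_tf+\p_x(\la_jf)| .
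\]
A $C^1$ arc $x=\gamma(t)$ is \emph{$j$-transversal} if $|\gamma'-\la_j|\ge d/2$ along it.

\begin{lem}\label{dc}
For every time slice of $G$, every $j$-transversal arc $\gamma$ in $G$, and $j\neq k$,
\[
\int|f|\,dx+\int_\gamma|f|\,dt\ls N_j(f),\qquad \iint_G|f\tilde f|\ls N_j(f)N_k(\tilde f).
\]
\end{lem}

\begin{proof}
The divergence theorem for $|f|(1,\la_j)$ shows that both $\mathrm{In}$ and $\mathrm{Out}$ are at most $N_j(f)$. Applying it below the slice, or to the left of the arc, gives the first estimate. For the second, let $j>k$ and differentiate $\iint_{a<x<y<b}|f(t,x)\tilde f(t,y)|\,dx\,dy$ in $t$. The result is $-\int(\la_j-\la_k)|f\tilde f|\,dx$, plus terms bounded by the source or lateral flux of one function times the mass of the other. Now integrate in $t$.
\end{proof}

We call $G$ a \emph{trapezoid} if $a'=\Lambda$ and $b'=-\Lambda$; triangles are allowed. In the next two lemmas $u$ is a solution with values in $K$.

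\begin{lem}\label{gl}
There is $\ve_0>0$ such that, if $V=\int|w|\,dx\le\ve_0$ on the base of a trapezoid $G$, then $Q(G)\ls V^2$ and $N_j(w_j)\ls V$. In particular $\int\hat w_i\,dt\ls V$ in $G$. The same holds with time reversed.
\end{lem}

\begin{proof}
Waves enter only through the base, so $N_j(w_j)\ls V+Q$ by \eqref{cons}. Lemma \ref{dc} gives $Q\ls(V+Q)^2$. Since $Q$ is a continuous function of the height of $G$ and vanishes at height zero, the claim follows.
\end{proof}

\begin{lem}\label{nc}
Let $G$ be a trapezoid or a strip with base at $t_0$, and let $\mathcal J$ contain all the indices, or all but one. Suppose that along the $j$-characteristics in $G$, for $j\in\mathcal J$,
\[
\rho_j(t)\ge c\rho_j(t')\quad(t_0\le t'\le t),\qquad \int\hat w_j\,dt\le\ve .
\]
If $\ve/c$ is small, then $W=\max_{j\in\mathcal J}|w_j|$ satisfies $\sup_GW\le2c^{-1}\sup W(t_0,\cdot)$.
\end{lem}

\begin{proof}
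For $j\in\mathcal J$ and $k\ne l$ we have $|w_kw_l|\le\hat w_jW$. Integrate the equation for $m_j$ and divide by $\rho_j(t)$. This gives $\sup_GW\le c^{-1}\sup W(t_0,\cdot)+C\ve c^{-1}\sup_GW$.
\end{proof}

\section{Finiteness of the total interaction}\label{S3}

In this section $u_0$ is tame and \eqref{L} is not assumed. Fix $M$ and times $t_\nu\to T$ with $\int|w(t_\nu,x)|\,dx\le M$. Introduce the auxiliary speeds $\la_0=-\Lambda$, $\la_{n+1}=\Lambda$ and $\la_{n+2}=\Lambda+1$. They carry no waves, so $\hat w_0=\hat w_{n+1}=|w|$. Two characteristics of different families meet at most once, and the one with the larger index crosses from left to right.

\begin{lem}\label{lens}
Let $1\le i\le n+1$, and let $\gamma$ be an $i$-characteristic ending at $(T,x_0)$ with $\int_\gamma\hat w_i\,dt<\infty$. Then there is an $(i-1)$-characteristic $\beta\ge\gamma$, ending at the same point, such that
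\[
\int_\beta\hat w_{i-1}\,dt<\infty,\qquad Q(\{\gamma\le x\le\beta\})<\infty .
\]
\end{lem}

\begin{proof}
For $s<T$, let $\beta_s$ be the backward $(i-1)$-characteristic from $(s,\gamma(s))$. As $s\to T$, these curves increase to an $(i-1)$-characteristic $\beta$, and $|\beta-x_0|\le\Lambda\tau$. Choose $t_0$ so that $\int_{t_0}^T\hat w_i\,dt\le\ve$ on $\gamma$, where $\ve$ will be small in terms of $K$ and $M$. Let $\sigma$ be the forward $(i+1)$-characteristic from $(t_0,\gamma(t_0))$.

\emph{Step 1: a sideways estimate.} Fix $t_0<t_\nu<s<T$, and put $I=[\gamma(t_\nu),\min(\sigma,\beta_s)(t_\nu)]$. For $a\in I$, let $\xi_a$ be the $i$-characteristic through $(t_\nu,a)$. Let $f(a)$ be the integral of $\hat w_i$ over the arc of $\xi_a$ that runs from $\sigma$ to $\beta_s$. For $a\le b$ in $I$, consider
\[
G=\{t_0\le t\le s,\ \xi_a\le x\le\min(\xi_b,\sigma,\beta_s)\},\qquad V=\int_a^b|w(t_\nu,x)|\,dx .
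\]
The top and bottom of $G$ are points, and its right boundary moves with speed between $\la_{i-1}$ and $\la_{i+1}$. So the families $j>i$ enter $G$ only through $\xi_a$, and the families $j<i$ leave it only through $\xi_a$. The $i$-characteristics enter before time $t_\nu$ and leave after it. Writing $Q=Q(G)$, we get
\[
N_j(w_j)\ls f(a)+Q\quad(j\ne i),\qquad N_i(w_i)\ls V+Q .
\]
By Lemma \ref{dc},
\[
Q\ls(f(a)+Q)(V+f(a)+Q),\qquad f(b)\ls f(a)+Q .
\]
By continuity in $b$, there is $\ve_1=\ve_1(K)$ such that $V,f(a)\le\ve_1$ implies $Q\le f(a)$ and $f(b)\le Cf(a)$.

Divide $I$ into at most $1+M/\ve_1$ intervals with $V\le\ve_1$, and iterate from the left endpoint, where $f\le\ve$. If $\ve$ is small, we obtain
\begin{equation}\label{side}
f\le C_M\ve\ \text{ on }I,\qquad Q(G)\le C_M\ve\ \text{ for }[a,b]=I .
\end{equation}
The constant does not depend on $t_0$, $\nu$ or $s$.

\emph{Step 2: $\sigma$ meets $\beta$ before time $T$.} Suppose not, and fix $t\in(t_0,T)$. The forward $i$-characteristic $\xi$ from $(t,\sigma(t))$ stays between $\gamma$ and $\sigma$, and $\sigma<\beta$. Hence $\xi$ ends at $(T,x_0)$. Apply \eqref{side} with $t_\nu>t$ and let $s\to T$. This gives $\int_\xi\hat w_i\le C_M\ve$. By \eqref{Du}, the speed of $\xi$ varies by at most $d/2$ if $\ve$ is small. Its mean speed therefore satisfies
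\[
\frac{x_0-\sigma(t)}{\tau}\le\sigma'(t)-\frac d2 .
\]
Thus $y=(\sigma-x_0)/\tau$ satisfies $y'\ge d/(2\tau)$. This contradicts $|y|\le\Lambda$.

\emph{Step 3.} Choose $t_\nu>t_0$ with $\sigma(t_\nu)\ge\beta(t_\nu)$. The region $G_s=\{t_\nu\le t\le s,\ \gamma\le x\le\beta_s\}$ is contained in the region of \eqref{side}, so $Q(G_s)\le C_M\ve$. The families $j\ge i$ enter $G_s$ only through its base and through $\gamma$. The families $j<i$ leave it only through $\gamma$. Hence Lemma \ref{dc} bounds $\int_{t_\nu}^s\hat w_{i-1}\,dt$ on $\beta_s$, independently of $s$. Let $s\to T$ and use Fatou's lemma.
\end{proof}

\begin{prop}\label{fin}
The bounds \eqref{Qfin} hold, and $\int_\gamma|w_j|\,dt$ is bounded uniformly over all $j$-transversal arcs. The function $m_j^*(\al)=\sup_{t<T}|m_j(t,\al)|$ is integrable, and $m_j(t,\al)$ has a finite limit $m_j(T,\al)$ for almost every $\al$.
\end{prop}

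\begin{proof}
We may assume that $|w(t_\nu,x)|\,dx$ converges weakly to a finite measure $\mu$. Fix $x_0$. Choose a small $r$ so that $[x_0-r,x_0)$ and $(x_0,x_0+r]$ have $\mu$-measure less than $\ve_0$. Apply Lemma \ref{gl} backward from $\{t_\nu\}\times[x_0-r,x_0-r']$, and likewise on the right. Let $\nu\to\infty$ and then $r'\to0$. We find that $Q$ is finite on $\{\Lambda\tau<|x-x_0|<r-\Lambda\tau\}$, and that $|w|$ is integrable along the line $x=x_0-\Lambda\tau$.

This line is an $(n+1)$-characteristic. Apply Lemma \ref{lens} for $i=n+1,n,\dots,1$. The last curve obtained is $x=x_0+\Lambda\tau$, so $Q$ is also finite on the cone $|x-x_0|\le\Lambda\tau$. Hence $Q$ is finite near every point $(T,x_0)$. For large $|x|$ it is finite by Lemma \ref{gl}, applied from $t=0$. This proves the first bound in \eqref{Qfin}.

Lemma \ref{dc} on large trapezoids now bounds the total variation and the integrals over arcs. Finally, \eqref{lag} gives $\iint|\p_tm_j|\,d\al\,dt\ls Q([0,T)\times\R)$.
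\end{proof}

\section{The blowup rate and the singular set}\label{S4}

Hypothesis \eqref{L} is in force in Sections \ref{S4}--\ref{S7}. Let $H(t)$ be the maximum of $|w_i|$ on $[0,t]\times\R$ over the genuinely nonlinear families, with $H=0$ if there are none.

\subsection{The blowup rate}

\begin{lem}\label{dbl}
For each $B\ge1$ there is $\ve=\ve(K,B)>0$ with the following property. Let $H$ first reach the value $b$ at a time $t'\ge6/b$. Suppose that, on the time interval $\{t<T:|t-t'|\le6/b\}$,
\[
u\in K,\qquad |w|\le B\max(b,H(t)),\qquad \int\hat w_i\,dt\le\ve\ \text{ along all characteristics.}
\]
Then $H$ reaches $2b$ no later than $t'+6/b$.
\end{lem}

\begin{proof}
Otherwise $|w|\le2Bb$ on this interval, and so $T>t'+6/b$. Take a genuinely nonlinear characteristic with $|w_i(t')|=b$. By \eqref{ric},
\[
\Big|w_i(t)-w_i(t')+\int_{t'}^tw_i^2\Big|\le CBb\ve\le b/2 .
\]
If $w_i(t')=b$, then $w_i\ge b/2$ before $t'$, and hence $w_i(t'-6/b)\ge2b$. If $w_i(t')=-b$, the same argument gives $w_i(t'+6/b)\le-2b$. Both are contradictions.
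\end{proof}

\begin{prop}\label{rate}
If $u_0$ is tame, then $\tau|w|$ is bounded.
\end{prop}

\begin{proof}
Constants may now depend on the solution.

\emph{Step 1: $|w|\le B\max(1,H)$ for some $B$.} Let $j$ be linearly degenerate. Then $\rho_j\approx1$ by \eqref{lag} and Proposition \ref{fin}. Since $m_j^*\in L^1$, the integral of $|w_j|$ over short intervals is uniformly small. Also $Q([t_0,T)\times\R)\to0$ as $t_0\to T$. By Lemma \ref{dc} on triangles, the integral $\int_{t_0}^T|w_j|\,dt$ along characteristics of other families tends to zero uniformly as $t_0\to T$.

In the equation for $m_j$, the terms containing $w_j$ are removed by a bounded integrating factor. In each remaining term, bound one factor by its supremum and integrate the other. If there is a genuinely nonlinear factor, take the supremum of that one. The maximum $W(t)$ of the linearly degenerate components on $[0,t]\times\R$ then satisfies $W(t)\le CW(t_0)+CH(t)+\frac12W(t)$, for $t_0$ near $T$. This proves the claim. In particular $H(t)\to\infty$.

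\emph{Step 2: uniformly over intervals $I$,}
\begin{equation}\label{nonc}
\int_I|w(t,x)|\,dx\le2n|I|/\tau+o(1)\qquad(t\to T).
\end{equation}
It suffices to show that $\int(|m_j|-2\rho_j/\tau)_+\,d\al\to0$. The integrand is at most $m_j^*$. If the limit $m_j(T,\al)$ exists, then so does $\rho_j(T,\al)$, by \eqref{lag}. If $\rho_j(T,\al)>0$ or $m_j(T,\al)=0$, the integrand tends to zero. Otherwise $g_j=1$, and \eqref{lag} gives $\rho_j/\tau\to|m_j(T,\al)|$, with the same conclusion. Dominated convergence proves \eqref{nonc}.

\emph{Step 3.} Let $H$ first reach $2^k$ at time $t_k$, and put $y_k=2^k(T-t_k)$. By \eqref{nonc} and Lemma \ref{gl}, there is $Y>12$ such that Lemma \ref{dbl} applies with $b=2^k$ whenever $k$ is large and $y_k\ge Y$. In that case $t_{k+1}-t_k\le6\cdot2^{-k}$, and $y_{k+1}\ge2(y_k-6)\ge Y$. By induction $T-t_k\le12\cdot2^{-k}$, which contradicts $y_k\ge Y$. So $y_k<Y$ for all large $k$, and $\tau H$ is bounded.
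\end{proof}

\subsection{Behaviour along characteristics}

Along a genuinely nonlinear characteristic of a tame solution, put $z=\tau w_i$ and $s=-\log\tau$. By \eqref{ric} and \eqref{lag},
\begin{equation}\label{z}
\frac{dz}{ds}=-z(1+z)+\phi_1,\qquad \frac{d\log\rho_i}{ds}=z+\phi_2,\qquad
\Phi(t):=\int_{s(t)}^\infty(|\phi_1|+|\phi_2|)\,ds\ls\int_t^T\hat w_i\,dt .
\end{equation}
Here and in the next lemma, constants depend only on $K$ and on bounds for $\tau|w|$ and $\int\hat w_i\,dt$ over the times considered.

\begin{lem}\label{ode}
\begin{enumerate}[$(a)$]
\item $z\ge-1-\Phi$, and $(\rho_i/\tau)(t')\ls(\rho_i/\tau)(t)$ for $t'\le t$.
\item On an interval where $z\ge-\frac34$, both $\int|z|\,ds$ and the variation of $\log\rho_i$ are $O(1)$. On an interval where $z\le-\frac14$, the variation of $\log(\rho_i/\tau)$ is $O(1)$.
\item Let $\Phi(t')\le\frac14$. If $z\ge-\frac12$ at some time $t\ge t'$, then $z\ge-\frac34$ afterwards, and $\rho_i$ has a finite positive limit. Otherwise $|1+z|\le\Phi$ on $[t',T)$, and $\rho_i/\tau$ has a finite positive limit.
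\end{enumerate}
\end{lem}

\begin{proof}
The bounded function $\zeta=\max(-1-z,0)$ satisfies $d\zeta/ds\ge\zeta-|\phi_1|$. Hence $\zeta(s)\le\int_s^\infty e^{s-s'}|\phi_1|\,ds'$. Since $d\log(\rho_i/\tau)/ds\ge-\zeta-|\phi_2|$, this proves $(a)$. Part $(b)$ follows from
\[
\frac{d|z|}{ds}\le-\frac{|z|}4+|\phi_1|\quad(z\ge-\tfrac34),\qquad \frac{d|1+z|}{ds}\ge\frac{|1+z|}4-|\phi_1|\quad(z\le-\tfrac14).
\]
Since $-z(1+z)\ge0$ on $[-1,0]$, within this range $z$ can decrease by at most $\Phi$. Together with $(b)$, this gives the first case of $(c)$. In the second case, use $(b)$ and integrate the inequality for $|1+z|$ from $s=\infty$.
\end{proof}

Each $X_j$ extends continuously to $t=T$, and $X_j(T,\cdot)$ is nondecreasing. We say that there is a \emph{centered wave} at $x_0$ if some $X_j(T,\cdot)$ equals $x_0$ on an interval $I$ of positive length. By Fatou's lemma, almost every label in $I$ is then focusing. If there is no centered wave at $x_0$, then $m_j^*\in L^1$ gives
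\begin{equation}\label{loc}
\lim_{r\to0}\ \sup_{\tau\le r}\int_{|x-x_0|\le r}|w|\,dx=0 .
\end{equation}

\begin{prop}\label{sing}
Let $u_0$ be tame. If no focusing characteristic ends at $(T,x_0)$, then $w$ is bounded near this point. If $u$ extends continuously to $t=T$, there is no centered wave.
\end{prop}

\begin{proof}
Under the first assumption there is no centered wave at $x_0$, so exactly one label $\al_j$ of each family reaches $(T,x_0)$. Let $\ve>0$ be small. By \eqref{loc} and Lemma \ref{gl}, $\int\hat w_j\,dt\le\ve$ in some trapezoid that is a neighbourhood of $(T,x_0)$ in $\{t<T\}$.

For a genuinely nonlinear $j$, Lemma \ref{ode} gives times arbitrarily close to $T$ at which $z>-\frac12$ for the label $\al_j$. At such a time the same holds for nearby labels. By Lemma \ref{ode}$(b),(c)$, in a smaller trapezoid we have $\rho_j(t)\ge c\rho_j(t')$ for $t'\le t$, with $c$ independent of $\ve$. For linearly degenerate $j$ this follows from \eqref{lag}. Now apply Lemma \ref{nc}.

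Next, suppose that $X_j(T,\cdot)$ is constant on $I$. Then $\tau^{-1}\int_I\rho_j\,d\al$ is the difference between the mean speeds, over $[t,T]$, of the two outermost characteristics. It tends to zero if $u$ is continuous up to $T$. But its lower limit is positive, by Lemma \ref{ode}$(c)$ and Fatou's lemma.
\end{proof}

\section{Uniform estimates for small local variation}\label{S5}

For each compact $K\subset\Omega$, fix a compact neighbourhood $K'\subset\Omega$. From now on $\Lambda$ and $d$ refer to $K'$. Fix also $\ve=\ve(K)>0$, small enough for the finitely many requirements of Sections \ref{S5} and \ref{S6}. Each requirement involves only constants $C_K$ that depend on $K$ alone.

Let $\mathcal O$ be the set of data for which there are $K$ and $0<t_0<T<t_1<\infty$ such that
\begin{equation}\label{O}
\overline{u([0,t_0]\times\R)}\subset\operatorname{int}K,\qquad \sup_{|I|=2\Lambda(t_1-t_0)}\int_I|w(t_0,x)|\,dx<\ve .
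\end{equation}
By \eqref{loc} and compactness, $\mathcal O$ contains every tame datum without a centered wave.

\subsection{Estimates for the first derivatives}

\begin{prop}\label{unif}
Each $u_0\in\mathcal O$ has a neighbourhood $\mathcal U\subset\mathcal O$ of tame data on which $T$ is continuous for the $C^1$ norm. There is a time $t_2>t_0$ such that every datum in $\mathcal U$ satisfies $T-t_2\approx1$ and
\begin{gather}
\int_{t_0}^T\hat w_j\,dt\le C_K\ve,\qquad \tau|w|\le C_K\ \text{ and }\ \tau g_jw_j\ge-1-C_K\ve\quad(t\ge t_2),\label{U1}\\
\rho_j(t,\al)\approx\rho_j(T,\al)+\tau\qquad(0\le t<T).\label{U2}
\end{gather}
Here, and until the end of Section \ref{S6}, implicit constants are uniform on $\mathcal U$.
\end{prop}

\begin{proof}
Condition \eqref{O} persists for nearby data. Consider their solutions for $t_0\le t<\min(T,t_1)$. By Lemma \ref{gl}, \eqref{Du} and continuity in $t$, they stay in $K'$, and $N_j(w_j)\le C_K\ve$ in every triangle with base at $t_0$.

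For linearly degenerate $j$, \eqref{lag} gives $|w_j(t)|\le2\sup|w(t_0)|+C_K\ve\sup_{[t_0,t]\times\R}|w|$. Hence $|w|\le B\max(b_0,H(t))$, where $B=B(K)$ and $b_0$ is a uniform bound for $|w|$ on $[0,t_0]$. After enlarging $b_0$, Lemma \ref{dbl} applies to every level $b\ge b_0$ whose time interval lies below $t_1$. Iterating it, we obtain
\begin{equation}\label{life}
T\le t+12/H(t)
\end{equation}
whenever $H(t)\ge b_0$ and one of the two sides is less than $t_1$.

For $u_0$ itself, $H(t)\to\infty$ as $t\to T$. Choose $t_2$ with $H(t_2)>b_0$ and $t_2+12/H(t_2)<t_1$. These inequalities persist for nearby data. So $T<t_1$ for them, and \eqref{life} holds on $[t_2,T)$. This gives $\tau|w|\le C_K$ and the upper semicontinuity of $T$. Lower semicontinuity is part of the local theory. Summing Lemma \ref{gl} over a cover by trapezoids bounds the total variation, so these data are tame.

The lower bound in \eqref{U1} is Lemma \ref{ode}$(a)$. By parts $(b)$ and $(c)$ of that lemma, a genuinely nonlinear $\rho_j$ is comparable to $\tau$ until the first time after $t_2$ at which $z\ge-\frac12$. From then on it is comparable to its value at that time. For the other families $\rho_j\approx1$. This proves \eqref{U2}.
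\end{proof}

\subsection{An estimate for the second derivatives}

The next estimate holds however many families focus.

\begin{lem}\label{second}
For smooth data in $\mathcal U$, we have $|\p_xw|\ls\tau^{-21/8}$.
\end{lem}

\begin{proof}
Primes on $w$ denote $x$-derivatives. Put $\tau_k=2^{-k}(T-t_2)$. Consider the time interval $\tau_k\ge\tau\ge\tau_k/2$, and rescale $t$ and $x$ so that $\tau_k=1$. Then $|w|\le C_K$, and the constants in the rescaled estimates depend only on $K$.

Let $Z$ and $P$ be the suprema of $|w_i''|$ and $(w_i'')_+$ over $i$, $x$ and this time interval. Let $Z_0$ and $P_0$ be the suprema at its initial time, and put $F=(1+Z)^{1/2}$. By Lemma \ref{app}$(a)$, $|w'|^2\ls P\le F^2$. Differentiating \eqref{ric} twice gives
\begin{equation}\label{third}
D_iw_i''+4g_iw_iw_i''+3g_i(w_i')^2=\sum_{j\ne i}\Big(O(F^2|w_j|+F|w_j'|)+c_{ij}(u)w_iw_j''\Big)+O(F),
\end{equation}
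with smooth $c_{ij}$. For $j\ne i$ we also have
\begin{equation}\label{ibp}
D_iw_j=(\la_i-\la_j)w_j'+O(1),\qquad D_iw_j'=(\la_i-\la_j)w_j''+O(F).
\end{equation}

Integrate \eqref{third} along an $i$-characteristic with the factor $\exp(4g_i\int w_i\,dt)$. This factor and its derivative are bounded. By \eqref{U1}, it is at least $2^{-4-C\ve}\ge1/17$. By \eqref{ibp} and an integration by parts, the terms $c_{ij}w_iw_j''$ contribute $O(F)$. Another integration by parts gives
\[
\int(w_j')^2\,dt\ls F+F^2\int|w_j|\,dt\ls F+\ve F^2\qquad(j\ne i).
\]
So the right side of \eqref{third} contributes $O(\sqrt\ve F^2+F^{3/2})$. The term $3g_i(w_i')^2$ is nonnegative and is $O(P)$. Therefore
\[
P\le17P_0+C\sqrt\ve Z+C_\ve,\qquad Z\le17Z_0+CP+C\sqrt\ve Z+C_\ve .
\]
Taking first $\kappa$ and then $\ve$ small, we get $P+\kappa Z\le18(P_0+\kappa Z_0)+C_\ve$.

In the original variables the last term is $C_\ve\tau_k^{-3}\ls8^k$. Induction on $k$ gives $|w''|\ls18^k\ls\tau^{-17/4}$, since $18<2^{17/4}$. Lemma \ref{app}$(a)$ then gives $|w'|^2\ls\tau^{-21/4}$.
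\end{proof}

\subsection{Estimates for the good components}

\begin{lem}\label{good}
Let $u_0\in\mathcal O$, and suppose that only the $i$th family has focusing characteristics. Then the same is true in a neighbourhood of $u_0$. In the coordinates $(t,\al)$ given by $x=X_i(t,\al)$, the functions $u$, $\rho_i$, $m_i$ and $w_j$ $(j\ne i)$ are bounded, with their derivatives up to order three, on $[0,T)\times\R$. The bounds are uniform in this neighbourhood.
\end{lem}

\begin{proof}
Let $j\ne i$ be genuinely nonlinear. By Lemma \ref{ode}, every $j$-characteristic has $z>-\frac14$ at some time $t\ge t_2$, and for large labels this holds at $t_2$. By compactness and \eqref{U1}, there is $t_3<T$ with $\tau w_j(t_3,\cdot)\ge-\frac13$. For nearby data $\tau w_j(t_3,\cdot)\ge-\frac12$. Thus $\rho_j(t)\ge C_K^{-1}\rho_j(t')$ for $t_3\le t'\le t$ and all $j\ne i$. In particular these families do not focus, and Lemma \ref{nc} bounds $\omega=(w_j)_{j\ne i}$.

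For the derivatives it suffices, by approximation, to treat smooth data. Write $\rho=\rho_i$ and $m=m_i$, and let $\p_t$ denote the derivative at fixed $\al$. Equations \eqref{Du} and \eqref{lag} have the form
\begin{equation}\label{G1}
\p_tu=\mathcal A(u)\omega,\qquad \p_t(\rho,m)=\mathcal M(u,\omega)(\rho,m),
\end{equation}
so $\rho$ and $m$ are bounded. For $j\ne i$, equation \eqref{ric} contains no $w_i^2$, and becomes
\begin{equation}\label{G2}
a_j\p_tw_j+\p_\al w_j=m\,\Psi_j(u)\omega+\rho\,\Xi_j(u)(\omega,\omega),\qquad a_j=\frac{\rho}{\la_j-\la_i}.
\end{equation}
All coefficients are smooth, and the left side equals $a_jD_jw_j$.

Let $1\le k\le3$, and suppose that $\p_t^l\omega$ is bounded for $l<k$. By \eqref{G1}, $|\p_t^lu|\ls1$ and $|\p_t^l(\rho,m)|\ls\rho+|m|$ for $l\le k$. Moreover $|\p_ta_j|\le C_K|m|+C\rho$. Apply $\p_t^k$ to \eqref{G2} and divide by $a_j$:
\[
|D_j\p_t^kw_j|\le(C_K|w_i|+C)|\p_t^k\omega|+C(1+|w_i|).
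\]
Along $j$-characteristics, $\int_{t_2}^T|w_i|\,dt\le C_K\ve$. So the term $C_K|w_i||\p_t^k\omega|$ can be absorbed, and Gronwall's inequality bounds $\p_t^k\omega$.

Finally, use induction on the number $l$ of $\al$-derivatives. Equation \eqref{G2} bounds $\p_\al^l\p_t^k\omega$ for $k+l\le3$. Then \eqref{G1} bounds $\p_\al^l(u,\rho,m)$ by Gronwall's inequality, and its time derivatives by differentiation.
\end{proof}

\section{Perturbation of the initial data}\label{S6}

Let $u_0\in\mathcal O$ be smooth. By Proposition \ref{sing} it has a focusing characteristic $X_i(\cdot,\al_0)$. Put $\psi(y)=y\exp(-y^2/(1-y^2))$ for $|y|<1$, and $\psi=0$ elsewhere. Then $\psi(0)=0$, $\psi'''(0)=-6$, and $\psi'\le1$ with equality only at $0$. Define
\begin{equation}\label{pert}
u_0^\theta=u_0-\theta\,\delta h\,\psi\Big(\frac{x-\al_0}h\Big)r_i(u_0),\qquad \delta=\eta h^3,\qquad 0\le\theta\le1 .
\end{equation}
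The perturbation is $O(\eta)$ in $\mathcal X$, uniformly for $h\le1$. We fix an arbitrarily small $\eta>0$ and let $h\to0$, so that $u_0^\theta\to u_0$ in $C^1$. A superscript $\theta$ refers to the datum $u_0^\theta$, and $T=T^0$.

\subsection{The first variation}

\begin{lem}\label{var}
Let $v=\p_\theta u^\theta$ and $\tau=T^\theta-t$. Then
\begin{gather}
|v|\ls\delta h/\tau,\qquad |v_j|\ls\delta h^2/\tau\quad(j\ne i),\label{V1}\\
\p_\theta X_i^\theta(t,\al)=-\delta h\,\psi\Big(\frac{\al-\al_0}h\Big)\mathcal B^\theta(t,\al)+O\big(\delta h^2(1+|\log\tau|)\big).\label{V2}
\end{gather}
Here $\mathcal B^\theta=\rho_i\int_0^tE_i\rho_i^{-2}\,dt'$ and $E_i=\exp\int_0^t\sum_{k\ne i}\tilde\Gamma_{iik}w_k\,dt'$, computed along $X_i^\theta(\cdot,\al)$. For $t\ge t_2$ we have $\mathcal B^\theta\approx1$.
\end{lem}

\begin{proof}
By \eqref{lin} and Gronwall's inequality, $N_j(v_j)\ls\delta h^2$ in trapezoids over $[0,t_0]$. In a triangle with base at $t_0$, Lemma \ref{dc} gives $\sum N_j(v_j)\le C\delta h^2+C_K\ve\sum N_j(v_j)$. Hence $\int|v_k|\,dt\ls\delta h^2$ along every $j$-characteristic with $j\ne k$.

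Along such a characteristic,
\[
\p_t(\rho_jv_j/E_j)=O\Big(\rho_j|w|\sum_{k\ne j}|v_k|\Big),\qquad E_j\approx1 .
\]
By \eqref{U1} and \eqref{U2}, $(\rho_j|w|)(t')\ls(\rho_j/\tau)(t)$ for $t'\le t$. Also $v_j(0,\cdot)=-\delta_{ij}\,\delta h\psi+O(\delta^2h^2)$ and $\rho_j\gtrsim\tau$. Therefore
\[
v_j=-\delta_{ij}\,\delta h\,\psi E_i/\rho_i+O(\delta h^2/\tau),
\]
which proves \eqref{V1}. Differentiating the equation for $X_i^\theta$ gives $\p_t(\p_\theta X_i^\theta/\rho_i)=\nabla\la_i\cdot v/\rho_i$. Since $g_i=1$ and $\rho_i(t)\ls\rho_i(t')$ for $t'\le t$, integration proves \eqref{V2}. The last claim follows by inserting \eqref{U2} into the definition of $\mathcal B^\theta$.
\end{proof}

\subsection{Separation of the families}

\begin{prop}\label{sep}
The data for which only one family focuses are dense in $\mathcal O$.
\end{prop}

\begin{proof}
We use \eqref{pert}. The constants $0<\kappa'\ll\kappa\ll1$ below do not depend on $h$. Both steps rest on the relation
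\begin{equation}\label{key}
h^2|\log h|\ll\delta^{5/8}=\eta^{5/8}h^{15/8}\ll h .
\end{equation}

\emph{Step 1: $T^\theta<T-\kappa\delta$ for some $\theta$.} Suppose not, and put $\tau=2\kappa\delta$ and $t=T-\tau$. For the unperturbed solution, $\tau w_i$ is close to $-1$ at $X_i(t,\al_0)$. By Lemma \ref{second}, $\tau w_i<-\frac34$ on an interval of length $c\tau^{13/8}$ starting at that point. On this interval $\rho_i\approx\tau$, by Lemma \ref{ode}$(b),(c)$. So its labels form an interval $[\al_0,\al_0+l]$ with $l\approx\tau^{5/8}\ll h$. Integrating \eqref{V2} in $\theta$ gives
\[
X_i^1(t,\al_0+l)-X_i^1(t,\al_0)\le C\kappa\delta l-c\delta l+O(\delta h^2|\log h|).
\]
By \eqref{key}, this is negative if first $\kappa$ and then $h$ are small. That is impossible, since $t<T^1$.

\emph{Step 2.} Let $\theta_1$ be the least $\theta$ with $T^\theta=T-\kappa\delta$. Suppose that $u^{\theta_1}$ has a focusing characteristic of a family $j\ne i$. Put $\tau=\kappa'\delta$ and $t=T^{\theta_1}-\tau$. By Lemmas \ref{ode}$(c)$ and \ref{second}, $w_j^{\theta_1}(t,\cdot)\le-1/(4\tau)$ on an interval $I$ of length $c\tau^{13/8}$.

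For $\theta\le\theta_1$ we have $T^\theta-t\ge\tau$. By \eqref{V1}, all the values $u^\theta(t,x)$ with $\theta\le\theta_1$ and $x\in I$ lie within $O(h)$ of one state. Let $\ell$ be the value of $\ell_j$ at that state. Then $|\ell v|\le|v_j|+O(h)|v|=O(h^2)$, and so
\[
\ell(u^{\theta_1}-u^0)=O(h^2)\quad\text{on }I .
\]
On the other hand, if $\kappa'/\kappa$ is small, then on $I$
\[
\p_x\,\ell(u^{\theta_1}-u^0)\le-\frac1{4\tau}+\frac{O(h)}\tau+\frac C{\kappa\delta}\le-\frac1{8\tau}.
\]
So this function varies by at least $c\tau^{5/8}/8$ on $I$, which contradicts \eqref{key}. Hence only the $i$th family focuses for $u_0^{\theta_1}$.
\end{proof}

\subsection{Uniqueness and nondegeneracy of the focus}

\begin{prop}\label{dense}
$\mathcal C$ is dense in $\mathcal O$.
\end{prop}

\begin{proof}
By Proposition \ref{sep} and Lemma \ref{good}, we may start from a smooth datum for which only the $i$th family focuses. We take $\eta$ so small that the bounds of Lemma \ref{good} hold for all the data \eqref{pert}. We drop the index $i$.

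Put $\mu=-\p_t\rho^0(T,\al_0)$, which is positive by Lemma \ref{ode}$(c)$. Let $h\to0$ and $(t,\al)\to(T,\al_0)$ with $t<T^\theta$. By equicontinuity, $\rho^\theta\to0$, $\p_t\rho^\theta\to-\mu$ and $E^\theta\to E^0(T,\al_0)$, uniformly in $\theta$. Writing $\rho^{-2}=-\p_t(\rho^{-1})/\p_t\rho$ near the upper limit of integration, we find
\[
\mathcal B^\theta\to\mathcal B_0=E^0(T,\al_0)/\mu>0 .
\]

Let $\theta_h$ minimize $T^\theta$, and put $t_h=T^{\theta_h}-h^4$ and $\tau_h=T-t_h$. Write $\al=\al_0+hy$. By \eqref{V2}, the functions
\[
y\mapsto(\delta h)^{-1}(X^\theta-X^0)(t_h,\al_0+hy)+\theta\mathcal B_0\psi(y)
\]
tend to zero uniformly in $y\in\R$ and $\theta$. Their fourth derivatives are bounded, because $\delta h=\eta h^4$. By Lemma \ref{app}$(b)$,
\begin{equation}\label{exp}
\p_\al^k(\rho^\theta-\rho^0)(t_h,\al)=-\delta h^{-k}\big(\theta\mathcal B_0\psi^{(k+1)}(y)+o(1)\big),\qquad k=0,2 .
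\end{equation}
Since $\rho^1(t_h,\al_0)>0$, this gives $\mu\tau_h\ge(1-o(1))\mathcal B_0\delta$.

Now let $\al$ be any zero of $\rho^{\theta_h}(T^{\theta_h},\cdot)$. Then $\rho^{\theta_h}(t_h,\al)=O(h^4)=o(\delta)$, and so
\[
\rho^0(t_h,\al)=\delta\big(\theta_h\mathcal B_0\psi'(y)+o(1)\big).
\]
By \eqref{U2}, the left side is $\gtrsim\tau_h\gtrsim\delta$. Hence $|y|\le1$ and $\tau_h=O(\delta)$. As $\rho^0(T,\al)\ge0$, the left side is then at least $(1-o(1))\mu\tau_h$. It follows that $\theta_h\to1$, and that all the zeros lie in an interval $|y|\le o(1)$.

We have $\p_\al^2\rho^0(T,\al_0)\ge0$, because $\al_0$ is a minimum point. So $\p_\al^2\rho^0(t_h,\al)\ge-o(h)$ on this interval. By \eqref{exp}, on the same interval
\[
\p_\al^2\rho^{\theta_h}(T^{\theta_h},\al)\ge(6\mathcal B_0-o(1))\eta h>0 .
\]
Thus the nonnegative function $\rho^{\theta_h}(T^{\theta_h},\cdot)$ has exactly one zero, which is nondegenerate. That is, $u_0^{\theta_h}\in\mathcal C$.
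\end{proof}

\section{Nongenericity of centered waves}\label{S7}

A large centered wave does not satisfy \eqref{O}, and it needs a different argument.

\begin{prop}\label{fan}
The tame data that produce a centered wave form a meager subset of $\mathcal D$.
\end{prop}

\subsection{A countable decomposition}

Let a tame solution have a centered wave of family $i$ at $x_0$. Let $I_j$ be the interval, possibly a point, on which $X_j(T,\cdot)=x_0$. From a fixed countable exhaustion of $\Omega$, choose $K$ containing the range of $u$. By Propositions \ref{fin} and \ref{rate} and Lemma \ref{ode}$(a)$, there is an integer $M$ such that
\begin{equation}\label{F1}
M^{-1}\le T\le M,\quad |x_0|\le M,\quad \tau|w|\le M,\quad \rho_j\ge\tau/M,\quad \int_\gamma|w_j|\,dt\le M
\end{equation}
for all $j$ and all $j$-transversal arcs $\gamma$.

\begin{lem}\label{approx}
For each $\eta>0$ there are an interval $J\subset I_i$ with distinct rational endpoints, an integer $L\ge M$, and smooth functions $\chi_j:\R\to[0,1]$ with $|\chi_j'|\le L$, with the following property. Define $w_j^0$ by $w_j^0(t,X_j(t,\al))=-\chi_j(\al)/\tau$. Then, in the cone $\{|x-x_0|\le2\Lambda\tau,\ \tau\le1/L\}$,
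\begin{gather}
|1+\tau w_i|\le\eta\quad\text{on the $i$-characteristics with labels in }J,\label{F2}\\
\int|w_j-w_j^0|\,dx+\int_\gamma|w_j-w_j^0|\,dt\le\eta\label{F3}
\end{gather}
for every time slice and every $j$-transversal arc $\gamma$.
\end{lem}

\begin{proof}
Let $f$ be the supremum of $\int_0^T\hat w_i\,dt$ over the interior labels of $I_i$, and let $\eta'>0$ be small. For some such label and some $t'<T$ we have $\int_0^{t'}\hat w_i\,dt>f-\eta'$. This persists on an interval $J$ of labels, on which therefore $\int_{t'}^T\hat w_i\,dt<\eta'$. Lemma \ref{ode}$(c)$ gives \eqref{F2} on $[t',T)$ for the focusing labels. These are dense in $J$, so \eqref{F2} holds on all of $J$.

For \eqref{F3}, take $\chi_j$ supported in the interior of $I_j$, and use the $j$-label as the variable of integration. Both integrals are at most
\[
C\int_{|X_j(T,\al)-x_0|\le3\Lambda/L}\ \sup_{\tau\le1/L}|m_j+\chi_j\rho_j/\tau|\,d\al .
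\]
For almost every $\al\in I_j$, Lemma \ref{ode} gives $\rho_j/\tau\to-m_j(T,\al)$ and $\rho_j/\tau\ls m_j^*(\al)$. So, as $L\to\infty$, this expression tends to $C\int_{I_j}(1-\chi_j)|m_j(T,\al)|\,d\al$. Choose first $\chi_j$ and then $L$.
\end{proof}

We shall fix $\eta\le1/100$ in terms of $K$ and $M$ only. Let $\mathcal E=\mathcal E(K,M,i,J,L)$ be the set of tame data with values in $K$ for which $X_i(T,\cdot)$ equals a constant $x_0$ on $J$, and \eqref{F1}--\eqref{F3} hold for some such $\chi_j$. Countably many of these sets cover the data in Proposition \ref{fan}. It remains to prove that each $\mathcal E$ is nowhere dense. Suppose instead that $\mathcal E$ is dense in a ball with smooth center $u_0$.

\subsection{Two solutions with nearly equal averages}

We choose below $S\ge2$ depending on $K$ and $M$, then $\eta$, then an integer $R$ depending also on $L$. Finally we let $h\to0$.

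Fix $\varphi\in C_c^\infty(-1,1)$ with $\varphi(0)=1$. Put $P=\lceil|\log h|^3\rceil$, and choose points $\al_1,\dots,\al_P$ in the middle third of $J$, at mutual distances at least $2h$. The $2^P$ data
\[
u_0+h^5\sum_{p=1}^P\sigma_p\,\varphi\Big(\frac{x-\al_p}h\Big)r_i(u_0),\qquad \sigma\in\{0,1\}^P,
\]
lie within $O(h)$ of $u_0$ in $\mathcal X$. Replace each of them by an element of $\mathcal E$ at distance less than $h^{10}$.

Sort these data by the point $(T_*,x_*)\in h^{10}\mathbb Z^2$ nearest to $(T,x_0)$. For the rest of this section put $\tau=T_*-t$ and $\tau_\nu=S^{-\nu}/(2L)$. Let $\bar\nu$ be the last index with $\tau_{\bar\nu}\ge h^{4.5}$, and let
\[
G=\{t\ge0,\ \tau\ge\tau_{\bar\nu},\ |x-x_*|\le\Lambda\tau\}.
\]
Divide each slice $\tau=\tau_\nu$ of $G$ into $R$ equal intervals. Sort the data further by the averages of the solution over these intervals, rounded to multiples of $h^{10}$. There are $O(|\log h|)$ averages, so the number of classes is at most $\exp(C|\log h|^2)<2^P$.

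Hence two solutions $u,\tilde u$ with $\sigma\ne\tilde\sigma$ lie in the same class. Put $v=\tilde u-u$, and let $\Pi$ replace a function by its averages on the $R$ intervals. With norms taken on slices of $G$,
\begin{equation}\label{F4}
\|v(0)\|_{L^1}\ls Ph^6,\qquad \|\Pi v\|_{L^1}\ls h^{10}\quad\text{at each }\tau=\tau_\nu .
\end{equation}
Estimate \eqref{F3} holds for both solutions in $G\cap\{\tau\le\tau_0\}$.

\subsection{Bootstrap estimate on the difference}

We work in the part of $G$ below the first time at which the bound $|v|\le h^{1/2}$ fails. Put $\bar u=(u+\tilde u)/2$, $\bar\la_j=\la_j(\bar u)$, $v_j=\ell_j(\bar u)v$, and
\[
\bar w_j=\ell_j(\bar u)\p_x\bar u=\tfrac12(w_j+\tilde w_j)+O(h^{1/2}/\tau).
\]
By Taylor's formula, $\bar u$ solves \eqref{eq} up to $O(|v|/\tau)$, and $v$ solves the linearization at $\bar u$ up to $O(|v|^2/\tau)$. The computation leading to \eqref{lin} gives
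\begin{equation}\label{F5}
\p_tv_j+\p_x(\bar\la_jv_j)=\sum_kb_{jk}v_k,\qquad b_{jk}=\sum_{l\ne k}\tilde\Gamma_{jkl}(\bar u)\bar w_l+O(h^{1/2}/\tau).
\end{equation}
A $k$-characteristic of $\bar u$ is $l$-transversal for both $u$ and $\tilde u$ when $l\ne k$. So \eqref{F1} gives $|b_{jk}|\le C/\tau$, and $\int|b_{jk}|\,dt\le C$ along such a characteristic, with $C=C(K,M)$.

Let $V_\nu$ be the $L^1$ norm of $v$ on the slice $\tau=\tau_\nu$.

\begin{lem}\label{step}
There is $C_1=C_1(K,M)\ge2$, independent of $S$, such that $V_{\nu+1}\le C_1V_\nu+Ch^{10}$. This holds provided that $\eta$ is small in terms of $K,M,S$, that $R$ is large in terms of $K,M,S,L$, and that $h$ is small.
\end{lem}

\begin{proof}
Rescale $t$ and $x$ so that $\tau_\nu=1$, and let $V$ be the rescaled value of $V_\nu$. Constants depend on $K$, $M$ and their subscripts. On $1\ge\tau\ge1/S$, Gronwall's inequality gives
\begin{equation}\label{crude}
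\|v\|_{L^1}+\sum_jN_j(v_j)\le C_SV .
\end{equation}
We split $v$ into a part bounded independently of $S$ and a part of bounded variation.

Let $f_j$ solve $\p_tf_j+\p_x(\bar\la_jf_j)=b_{jj}f_j$, with $f_j=v_j$ at $\tau=1$. Then $\|f_j\|_{L^1}\le CV$, with $C$ independent of $S$. The remainder $e_j=v_j-f_j$ vanishes at $\tau=1$ and solves
\[
(\p_t+\bar\la_j\p_x)e_j=a_je_j+\sum_{k\ne j}b_{jk}v_k,\qquad a_j=b_{jj}-\sum_l(\nabla\la_j\cdot r_l)(\bar u)\bar w_l .
\]
Define $a_j^0$ and $b_{jk}^0$ by dropping the error term in \eqref{F5} and replacing $\bar w_l$ by $\frac12(w_l^0+\tilde w_l^0)$. These coefficients are bounded by $C_S$. By the lower bound on $\rho_l$ in \eqref{F1}, their first derivatives are bounded by $C_{S,L}$. Let $e_j^0$ solve
\[
(\p_t+\bar\la_j\p_x)e_j^0=a_j^0e_j^0+\sum_{k\ne j}b_{jk}^0v_k,\qquad e_j^0=0\ \text{ at }\tau=1 .
\]
By \eqref{crude} and Lemma \ref{dc}, $|e_j^0|\le C_SV$.

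By \eqref{F3}, for small $h$ we have $\iint|a_j-a_j^0|\le C\eta$, and $\int|b_{jk}-b_{jk}^0|\,dt\le C\eta$ along $k$-characteristics of $\bar u$. If $\bar\rho_k$ is the Jacobian of these characteristics, then \eqref{F5} and \eqref{crude} give $\int\sup_t|\bar\rho_kv_k|\,d\al\le C_SV$. Hence, for small $\eta$,
\[
\|e_j-e_j^0\|_{L^1}\le C\iint\Big(|a_j-a_j^0||e_j^0|+\sum_{k\ne j}|b_{jk}-b_{jk}^0||v_k|\Big)\le C_S\eta V\le V .
\]

Next put
\[
p_j=\p_xe_j^0-\sum_{k\ne j}\frac{b_{jk}^0}{\bar\la_j-\bar\la_k}\,v_k .
\]
By \eqref{F5}, the terms $\p_x(b_{jk}^0v_k)$ cancel in the equation for $p_j$, and
\[
|\p_tp_j+\p_x(\bar\la_jp_j)|\le C_{S,L}(|p_j|+|e_j^0|+|v|).
\]
Thus $\|\p_xe_j^0\|_{L^1}\le C_{S,L}V$. At $\tau=1/S$, the decomposition $v=\sum_j\big(f_j+(e_j-e_j^0)+e_j^0\big)r_j(\bar u)$ now gives
\[
\|v-\Pi v\|_{L^1}\le(C+C_{S,L}/R)V .
\]
Choose $R$ large, return to the original scale, and use \eqref{F4}.
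\end{proof}

Fix $S=C_1^{100}$, and then fix $\eta$ and $R$. By Gronwall's inequality, $V_0\ls Ph^6$. Since $C_1^{\bar\nu}\le h^{-0.045}$, Lemma \ref{step} gives $V_\nu\ls Ph^{5.955}$. Estimate \eqref{crude} also holds on an incomplete last step. Summing it over the $O(|\log h|)$ steps and using Lemma \ref{dc}, we obtain
\begin{equation}\label{F6}
\|v(t)\|_{L^1}+\sum_{k\ne i}\int|v_k|\,dt\le h^{5.9},
\end{equation}
where the integral is taken along any $i$-characteristic of $\bar u$ in $G$. Since $|\p_xv|\ls1/\tau$ and $\tau\ge h^{4.5}$, Lemma \ref{app}$(c)$ gives
\begin{equation}\label{F7}
|v|\ls h^{0.7}.
\end{equation}
This improves the bootstrap bound, so \eqref{F6} and \eqref{F7} hold throughout $G$.

\subsection{Proof of Proposition \ref{fan}}

Choose $p$ with $\sigma_p\ne\tilde\sigma_p$, and follow the $i$-characteristic of $\bar u$ from $(0,\al_p)$. By \eqref{F1}, its $i$-labels with respect to $u$ and $\tilde u$ change at the rate $O(|v|/\tau)$. They therefore stay in $J$. In particular the curve stays in $G$, and \eqref{F2} gives $\tau\bar w_i\le-1+2\eta$ on it for $\tau\le\tau_0$. The other $\bar w_l$ have bounded integrals along it. So its Jacobian satisfies
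\[
\bar\rho_i\ls\tau^{1-2\eta}\le h^{-0.1}\tau .
\]
By \eqref{F5}, along this curve
\[
\p_t(\bar\rho_iv_i)=b_{ii}\bar\rho_iv_i+O\Big(h^{-0.1}\sum_{k\ne i}|v_k|\Big).
\]
Initially $|v_i|\ge h^5/2$. The integral of $|b_{ii}|$ is bounded, and by \eqref{F6} the last term contributes $O(h^{5.8})$. Hence $|\bar\rho_iv_i|\gtrsim h^5$ throughout. At $\tau=\tau_{\bar\nu}\approx h^{4.5}$ this gives $|v_i|\gtrsim h^{0.6}$, which contradicts \eqref{F7}. So $\mathcal E$ is nowhere dense. \qed

\section{Proof of main theorems}\label{S8}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

Proposition \ref{fin} gives \eqref{Qfin}. Suppose that $\rho_j(t,\al)\ge c\rho_j(t',\al)$ for all $j$, $\al$ and $t'\le t$, with $c>0$. Then $\rho_j\ge c$. Since $m_j^*\in L^1$, the integral of $|w|$ over short intervals is uniformly small. By Lemma \ref{gl}, $\int_{t_0}^T\hat w_j\,dt$ is then uniformly small for $t_0$ near $T$. Lemma \ref{nc} shows that $w$ is bounded, a contradiction. This proves Theorem \ref{T1}.

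In Theorem \ref{T2}(1), the upper bound is Proposition \ref{rate}. The lower bound follows from $|D_iw_i|\ls|w|^2$ and the unboundedness of $w$. Part (2) is Lemma \ref{ode}$(c)$ for genuinely nonlinear families. For the other families, $\log\rho_i$ has an integrable derivative by \eqref{lag}. Part (3) follows from (2) and Proposition \ref{sing}. \qed

\subsection{Proof of Theorem \ref{T3}}

A datum in $\mathcal C$ produces no centered wave. So it lies in $\mathcal O$, and Lemma \ref{good} applies. The function $\rho_i(T,\cdot)$ tends to $1$ at infinity, vanishes only at $\al_*$, and has a positive second derivative there. By the continuity of $T$ and the uniform bounds of Lemma \ref{good}, this function depends continuously on the datum in the uniform norm. By Lemma \ref{app}$(b)$, it does so in $C^2$. For nearby data it is therefore strictly convex near $\al_*$ and positive elsewhere. It is nonnegative, and it has a zero by Proposition \ref{sing}. Thus $\mathcal C$ is open.

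By Propositions \ref{unif} and \ref{dense}, $\mathcal O$ is open and $\mathcal O\setminus\mathcal C$ is nowhere dense. Every tame datum outside $\mathcal O$ produces a centered wave, and such data form a meager set by Proposition \ref{fan}. Baire's theorem now gives (1). The data in (2) lie in $\mathcal O$ by Proposition \ref{sing}, which proves (2).

For (3), estimate \eqref{U2} gives $\rho_i(t,\al)\gtrsim\min(1,(\al-\al_*)^2)$. Hence
\[
|X_i(t,\al)-X_i(t,\al')|\gtrsim\min(1,|\al-\al'|^3).
\]
The functions $u$ and $w_j$, $j\ne i$, are bounded and Lipschitz in $(t,\al)$. So they are continuous up to $T$ and bounded in $C^{1/3}$ as functions of $x$. The same then holds for $\p_x\varphi(u)=\sum_{j\ne i}(\nabla\varphi\cdot r_j)w_j$. Finally, at $t=T$,
\begin{align*}
x-x_*&=\tfrac16\p_\al^2\rho_i(T,\al_*)(\al-\al_*)^3+O(|\al-\al_*|^4),\\
u-u_*&=m_i(T,\al_*)(\al-\al_*)r_i(u_*)+O(|\al-\al_*|^2),
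\end{align*}
and $m_i(T,\al_*)<0$ by Theorem \ref{T2}(2). Eliminating $\al$ gives the expansion. \qed

\subsection{Proof of Corollary \ref{C4}}

By Lemma \ref{gl} and continuity in $t$, solutions with data in $\mathcal S$ have total variation $O(\ve_*)$ and stay within $O(\ve_*)$ of $K$. So such a datum lies in $\mathcal O$ if $T<\infty$. This proves (1).

For (2), put $b=\sup(-w_i(0,\cdot))$ and $W=\max_{j\ne i}|w_j|$. For $j\ne i$ we have $|D_jw_j|\ls W^2+|w_i|W$, and $\int|w_i|\,dt\ls\ve_*$ along $j$-characteristics. Hence $W\le2\ve_*b$ for $t<\min(T,2/b)$. On this time interval, \eqref{ric} gives $D_iw_i\le-\frac34w_i^2$ wherever $w_i\le-b$. So $T<2/b$. Thus, for $j\ne i$, $w_j$ is bounded and $\rho_j\approx1$.

These two bounds on the families $j\ne i$ can replace \eqref{L} in Propositions \ref{sing} and \ref{unif}, with $H$ defined from $w_i$ alone. They also replace the first paragraph of the proof of Lemma \ref{good}. Lemma \ref{second} and Proposition \ref{sep} are not needed, since only the $i$th family can focus. The rest of Lemma \ref{good}, Lemma \ref{var}, Proposition \ref{dense}, and the proofs above of the openness of $\mathcal C$ and of Theorem \ref{T3}(3) then apply without change. \qed

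\appendix
\section{Appendix}

\begin{lem}\label{app}
\begin{enumerate}[$(a)$]
\item If $f\in C^2(\R)$ is bounded and $f''\le P$ with $P\ge0$, then $(f')^2\le4P\|f\|_{L^\infty}$.
\item On $\R$, $\|f^{(k)}\|_{L^\infty}\le C_m\|f\|_{L^\infty}^{1-k/m}\|f^{(m)}\|_{L^\infty}^{k/m}$ for $0<k<m$.
\item On an interval $I$, $\|f\|_{L^\infty}\le C\|f\|_{L^1}^{1/2}\|f'\|_{L^\infty}^{1/2}+C\|f\|_{L^1}/|I|$.
\end{enumerate}
\end{lem}

\begin{proof}
For $(a)$, minimize over $y$ in $-2\|f\|_{L^\infty}\le f(x+y)-f(x)\le yf'(x)+Py^2/2$. Part $(b)$ is the Landau--Kolmogorov inequality. For $(c)$, note that $|f|\ge\frac12\|f\|_{L^\infty}$ on an interval of length $\min\big(|I|,\|f\|_{L^\infty}/(2\|f'\|_{L^\infty})\big)$.
\end{proof}

\end{document}
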